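\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Uniform Oriented Matroids Without Mutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study mutations of uniform oriented matroids. A mutation reverses the sign of a single basis; in an arrangement of pseudohyperplanes, it flips a simplicial cell. Las Vergnas conjectured in 1980 that a simplicial cell always exists. We prove that the conjecture is false even in the uniform case. Specifically, for every $r\ge 33$ and every $n\ge r+57$, we construct a uniform oriented matroid of rank $r$ on $n$ elements that has no mutation at all. We also give one of rank $25$ on $90$ elements. The proof has gadgets and connectors resembling those that Bonamy et al.\ used for flips of perfect matchings. It starts from a known oriented matroid of rank four in which one element lies in no mutation.
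\end{abstract}

\section{Introduction}

In a \emph{reconfiguration problem}, the solutions of a combinatorial problem are equipped with an elementary move, and one asks which solutions can be reached from which; see the survey~\cite{Heuvel}. An even more basic question is whether every solution admits a move.

We consider this question for a move that comes from geometry. Take $n$ vectors in general position in $\mathbb R^r$ and record the signs of all their $r\times r$ determinants. If the vectors follow a generic continuous motion, these signs change one at a time. Uniform oriented matroids are the combinatorial abstraction of such lists of signs, and the change of a single sign is called a mutation.

\subsection{The Mutation Problem}

A \emph{uniform chirotope} of rank $r$ on a finite set is an alternating map $\chi$ from the $r$-tuples of distinct elements to $\{+1,-1\}$ with the following property. For every $(r-2)$-tuple $A$ and all distinct $a,b,c,d$ outside $A$, the three signs
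\begin{equation}\label{eq:gp}
\chi(A,a,b)\,\chi(A,c,d),\qquad -\chi(A,a,c)\,\chi(A,b,d),\qquad \chi(A,a,d)\,\chi(A,b,c)
\end{equation}
are not all equal. A \emph{uniform oriented matroid} is a pair $\{\chi,-\chi\}$; this agrees with the usual definition by~\cite[Theorem~3.6.2]{OM}. It is \emph{realizable} if it comes from real vectors as above. Every $r$-subset is a \emph{basis}. A basis $B$ is a \emph{mutation} if negating $\chi$ on the orderings of $B$, and nowhere else, gives a uniform chirotope again.

Oriented matroids correspond to arrangements of pseudohyperplanes. In the uniform case, $B$ is a mutation exactly when its pseudohyperplanes bound a simplicial cell~\cite{RS}. Las Vergnas~\cite{LV} conjectured that every oriented matroid has a simplicial cell; see also~\cite[Section~7.3]{OM}. For uniform oriented matroids, the conjecture predicts a positive answer to the following question.

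\begin{quote}
\textsc{Mutation Problem}\\
Does every uniform oriented matroid have a mutation?
\end{quote}

The \emph{mutation graph} has the uniform oriented matroids of rank $r$ on a fixed $n$-set as its vertices, and two of them are adjacent if they differ by a mutation. The question is thus whether this graph is free of isolated vertices. Cordovil and Las Vergnas conjectured that it is even connected; see~\cite{RS}.

\subsection{Related Work}

\paragraph{Simplicial Cells.}
Shannon~\cite{Shannon} proved that in a realizable uniform oriented matroid every element lies in a mutation. Simplicial cells also exist in rank three~\cite{Levi} and in a class introduced by Mandel~\cite{Mandel} that contains the Euclidean oriented matroids. Richter-Gebert~\cite{RG} showed that Shannon's theorem fails for pseudoplanes. He constructed uniform oriented matroids of rank four with $4k$ elements and only $3k+1$ mutations, and one in which some element lies in no mutation. Bokowski and Rohlfs~\cite{BR} lowered the ratio from $3/4$ to $5/7$, and found an example with a mutation-free element on $17$ elements. Knauer and Marc~\cite{KM} used such examples to refute a conjecture of Mandel that would have implied the one of Las Vergnas.

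\paragraph{Connectivity under Mutations.}
The mutation graph is connected in rank three~\cite{Ringel} and for at most nine elements~\cite{KM}, and its realizable vertices induce a connected subgraph~\cite{R­S}. Disconnected flip graphs are known for triangulations of point sets~\cite{Santos} and for zonotopal tilings~\cite{Liu}. In those settings the underlying point or vector configuration is fixed, whereas in the mutation graph every sign may change.

\paragraph{Non-uniform Examples.}
We recall a recent announcement, by Gu and Knauer if our memory is right, of a non-uniform oriented matroid of rank $7$ on $24$ elements without a simplicial cell, and of a disconnected mutation graph with the same parameters. We have not been able to confirm this reference, and we use nothing from it. We claim no priority for either of these two conclusions. Results of this kind can be derived from the $2$-sum of two oriented matroids along mutation-free elements, and Corollary~\ref{cor:seven} is a version of that argument. A $2$-sum is not uniform, however, and perturbing it creates new bases about which the argument says nothing. The Mutation Problem requires control of every basis. We know of no earlier uniform oriented matroid without mutations.

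\paragraph{Gadgets and Connectors.}
Bonamy et al.~\cite{PMR} proved that reachability between perfect matchings under flips is PSPACE-complete, by simulating the constraint logic of Hearn and Demaine~\cite{HD}. Their gadgets meet only in \emph{connectors}. A perfect matching covers each connector from exactly one of its two sides, and this is all that one gadget learns about its neighbor. Their \textsc{or} gadget forces at least one incident edge into a prescribed state. Our construction resembles this scheme, with bases in place of perfect matchings, and we use its terminology. The operation we use for gluing is related to the $2$-sum and to the union of Lawrence and Weinberg~\cite{LW}. Like the construction in~\cite{CLY}, it assembles a chirotope from pieces and checks~\eqref{eq:gp} locally.

\subsection{Our results}

We answer the Mutation Problem in the negative as soon as the rank and the corank are large enough. More specifically, we prove the following.
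\begin{itemize}
\item For all $r\ge33$ and $n\ge r+57$, and for $(r,n)=(25,90)$, some uniform oriented matroid of rank $r$ on $n$ elements has no mutation (Theorem~\ref{thm:main}).
\item For these parameters and their duals, the mutation graph has an isolated vertex, and there is a simple arrangement of pseudohyperplanes without a simplicial cell (Corollary~\ref{cor:cells}).
\end{itemize}

The construction has two kinds of gadgets. A \emph{blocking gadget} prevents a basis from being a mutation whenever the basis covers its connectors in one particular way. The \emph{frame} acts as an \textsc{or} gadget: every basis that it does not block by itself puts at least one blocking gadget into that state.

Statements marked with $(\ast)$ are proved in the Appendix.

\subsection{Notation}

We refer to~\cite{OM} for standard notions such as minors, duality and reorientation. We identify a basis with any of its orderings when the order does not matter. For a tuple $B$, an entry $a$ of $B$ and an element $b\notin B$, let $B_{a\to b}$ be the tuple in which $b$ takes the place of $a$.

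A \emph{lock} of a basis $B$ in $\chi$ consists of two distinct \emph{rows} $a,c\in B$ and two distinct \emph{columns} $b,d\notin B$ such that
\begin{equation}\label{eq:lock}
\chi(B_{a\to b})\,\chi(B_{a\to d})\,\chi(B_{c\to b})\,\chi(B_{c\to d})=-1 .
\end{equation}
The four bases in~\eqref{eq:lock} are the \emph{witnesses} of the lock. The product does not depend on the ordering of $B$. It is also unchanged if each of the four signs is multiplied by a sign that depends only on its row, or only on its column.

Two disjoint pairs in a cyclically ordered set \emph{separate} each other if their elements alternate around the cycle.

\section{Oriented matroids without mutations}\label{sec:main}

This section is devoted to our main theorem.

\begin{theorem}\label{thm:main}
Suppose that $r\ge33$ and $n\ge r+57$, or that $(r,n)=(25,90)$. Then there is a uniform oriented matroid of rank $r$ on $n$ elements that has no mutation.
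\end{theorem}

We use the following form of the standard description of mutations (cf.~\cite{RS}).

\begin{lemma}[$\ast$]\label{lem:lock}
A basis of a uniform chirotope is a mutation if and only if it has no lock.
\end{lemma}

Our task is therefore to construct a uniform chirotope in which every basis has a lock.

\paragraph{Blocking gadget.}
We rely on the following published result. Richter-Gebert gave the first example, and the size stated here is due to Bokowski and Rohlfs.

\begin{theorem}[\cite{RG,BR}]\label{thm:R}
There is a uniform chirotope $R$ of rank four on $17$ elements with an element $f$ that belongs to no mutation of $R$.
\end{theorem}

Write the ground set of $R$ as $E\cup\{f\}$, where $|E|=16$, and put $z_4:=f$. Every uniform chirotope has a uniform single-element extension of the same rank, for instance a lexicographic one~\cite[Section~7.2]{OM}. By duality, every uniform chirotope is also the contraction of a single element in a uniform chirotope whose rank is larger by one. We apply the first fact three times, adding elements $z_1,z_2,z_3$, and then the second fact twelve times, adding $z_5,\dots,z_{16}$. With $Z:=\{z_1,\dots,z_{16}\}$, we obtain a uniform chirotope $G$ of rank $16$ on $E\cup Z$ such that
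\begin{equation}\label{eq:G}
G(x_1,x_2,x_3,x_4,z_5,\dots,z_{16})=R(x_1,x_2,x_3,x_4)
\end{equation}
for all distinct $x_1,\dots,x_4\in E\cup\{z_4\}$. This is our \emph{blocking gadget}, and $z_1,\dots,z_{16}$ are its \emph{connectors}.

\paragraph{Attaching a gadget.}
Let $\Sigma$ be a uniform chirotope of rank $r$ on $F\cup Z$, where $F$ is disjoint from $E\cup Z$. Let $B$ be an $r$-tuple of distinct elements of $F\cup E$, and let $X$ be the subsequence of its entries that lie in $E$. The length $k$ of $X$ is the \emph{level} of $B$. Let $\bar B$ be obtained from $B$ by overwriting these $k$ entries, from left to right, with $z_1,\dots,z_k$. We define
\begin{equation}\label{eq:attach}
\chi(B):=\Sigma(\bar B)\cdot G(X,z_{k+1},\dots,z_{16}),
\end{equation}
and say that $\chi$ is obtained by \emph{attaching} the gadget to $\Sigma$. As in~\cite{PMR}, each connector is covered from exactly one side: $z_1,\dots,z_k$ by the basis of $\Sigma$, and the others by the basis of $G$. Since $|E|=|Z|$, the number of elements does not change.

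\begin{lemma}[$\ast$]\label{lem:attach}
The map $\chi$ is a uniform chirotope of rank $r$ on $F\cup E$.
\end{lemma}

For a basis of level $k$, we call $z_k$ the \emph{row marker} if $k\ge1$, and $z_{k+1}$ the \emph{column marker} if $k\le15$. The next lemma shows that $\chi$ inherits locks from both sides.

\begin{lemma}[$\ast$]\label{lem:transfer}
Let $B$ be a basis of $\chi$ of level $k$, and put $X:=B\cap E$ and $Y:=B\cap F$.
\begin{enumerate}
\item[\textup{(a)}] Suppose that $\bar B$ has a lock in $\Sigma$ that consists of elements of $F$ and at most one of the two markers. Then $B$ has a lock in $\chi$. It is obtained by replacing the row marker, if it occurs, with an element of $X$, and the column marker, if it occurs, with an element of $E\setminus X$.
\item[\textup{(b)}] If $k=3$ and $y\in Y$, then $B$ has a lock in $\chi$ with rows in $X\cup\{y\}$ and columns in $E\setminus X$.
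\end{enumerate}
\end{lemma}

We can attach several copies of the gadget, with ground sets $E^j\cup Z^j$, along disjoint sets of connectors $Z^j=\{z^j_1,\dots,z^j_{16}\}$. The result is given by~\eqref{eq:attach}, where $\bar B$ is now overwritten for all the copies and there is one factor $G$ for each copy. In particular, the order of attachment is irrelevant, and any copy may be regarded as the last one attached.

\paragraph{Frame.}
The \emph{frame} is the alternating chirotope of rank $r$ on $\{1,\dots,n\}$, that is,
\[
\Sigma(v_1,\dots,v_r):=\prod_{i<j}\sgn(v_j-v_i).
\]
It is realized by the vectors $(1,v,\dots,v^{r-1})$. We regard its ground set as cyclically ordered.

\begin{lemma}[$\ast$]\label{lem:frame}
Let $B$ be a basis of the frame. Distinct rows $a,c\in B$ and distinct columns $b,d\notin B$ form a lock of $B$ if and only if $\{a,c\}$ separates $\{b,d\}$.
\end{lemma}

\paragraph{Construction.}
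Let $p\ge5$ be odd, let $\varphi\ge1$ be an integer, and suppose that
\begin{equation}\label{eq:param}
18p\le n\le(16+2\varphi)p,\qquad r\ge 2\varphi+23,\qquad n-r\ge2\varphi+43 .
\end{equation}
We divide the cycle of the frame into $2p$ \emph{slots} $S_1,\dots,S_{2p}$, with indices taken modulo $2p$, and $2p$ \emph{blocks}. Slots and blocks are intervals, and they alternate around the cycle. For $1\le j\le p$, we place the connectors of the $j$-th gadget in two opposite slots:
\begin{itemize}
\item its \emph{head} $S_{2j}$ consists of $z^j_1,z^j_2,z^j_3$;
\item its \emph{tail} $S_{2j+p}$ consists of $z^j_4,\dots,z^j_{16}$.
\end{itemize}
Since $p$ is odd, every slot is used exactly once, and heads and tails alternate. The remaining $n-16p$ elements are called \emph{fillers}. By the first condition in~\eqref{eq:param}, we can distribute them so that each block contains at least one and at most $\varphi$ of them.

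Let $\chi$ be obtained by attaching all $p$ gadgets to the frame. By Lemma~\ref{lem:attach}, it is a uniform chirotope of rank $r$ on $n$ elements, namely the fillers and $E^1\cup\dots\cup E^p$. The correctness of the construction is the content of the following lemma.

\begin{lemma}\label{lem:correct}
Every basis of $\chi$ has a lock.
\end{lemma}

\begin{proof}
Suppose that a basis $B$ has no lock. Let $k_j:=|B\cap E^j|$ be the level of the $j$-th gadget. Let $I$ be the set of fillers in $B$, and $O$ the set of fillers outside $B$. Then
\begin{equation}\label{eq:count}
r=|I|+\sum_j k_j,\qquad n-r=|O|+\sum_j(16-k_j).
\end{equation}
The row marker of gadget $j$ lies in its head if $1\le k_j\le3$, and in its tail if $k_j\ge4$. The column marker lies in its head if $k_j\le2$, and in its tail if $3\le k_j\le15$.

By Lemma~\ref{lem:frame}, and by Lemma~\ref{lem:transfer}(a) applied to the gadgets one after another, the following configuration would give a lock of $B$ and is therefore excluded.
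\begin{quote}
$(\dagger)$ Two elements, each in $I$ or a row marker, separate two elements, each in $O$ or a column marker, and no gadget contributes both of its markers.
\end{quote}

\emph{Step 1: $I$ and $O$ are non-empty intervals in the cyclic order of the fillers.}
Suppose that $I=\emptyset$. As $r>16$, two different gadgets have positive level. Their row markers lie in different slots, so each of the two arcs between them contains a filler. These fillers are in $O$, and we obtain $(\dagger)$. Similarly, suppose that $O=\emptyset$. As $n-r>16$, two different gadgets have column markers, and these are separated by two fillers in $I$. Hence $I$ and $O$ are non-empty. They are intervals because no two elements of $I$ separate two elements of $O$.

\smallskip
Every slot has two \emph{neighbors}, the fillers directly before and after it. Call a slot \emph{full} if both neighbors are in $I$, and \emph{empty} if both are in $O$.

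\smallskip
\emph{Step 2: a full slot contains no column marker, and an empty slot contains no row marker.}
The neighbors of a full slot separate any element of the slot from any element of $O$. Since $O\ne\emptyset$, a column marker in the slot would give $(\dagger)$. The second claim follows in the same way from $I\neq\emptyset$.

\smallskip
\emph{Step 3: some head is full, and some tail is empty.}
Suppose that no head is full. Then the interval $I$ does not pass over any head, so it lies in the two blocks between two consecutive heads. Thus $|I|\le2\varphi$, and all slots are empty except possibly these two heads and the tail between them. By Step~2, every gadget of positive level has its row marker in one of these three slots. A row marker in a head means level at most $3$. Now~\eqref{eq:count} gives $r\le2\varphi+3+3+16$, contrary to~\eqref{eq:param}.

Suppose next that no tail is empty. Then $O$ lies in the two blocks between two consecutive tails, and all slots are full except possibly these two tails and the head between them. Every gadget of level less than $16$ has its column marker in one of these three slots. A column marker in a tail means $16-k_j\le13$. Hence $n-r\le2\varphi+13+13+16$, again contrary to~\eqref{eq:param}.

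\smallskip
\emph{Step 4: some gadget has a full head and an empty tail.}
Let $H$ be a full head and $T$ an empty tail, and let $H'$ and $T'$ be the slots opposite to them. If $H'$ is empty or $T'$ is full, we are done. Otherwise $T\ne H'$, so the four slots are distinct, and the opposite pair $\{H,H'\}$ separates the opposite pair $\{T,T'\}$. Each of $H,H'$ has a neighbor in $I$, and each of $T,T'$ has a neighbor in $O$. These four fillers are distinct, because opposite slots have no common neighbor. Each is next to its own slot, so they appear in the same cyclic order as the slots. This is $(\dagger)$, a contradiction.

\smallskip
Let gadget $j$ be as in Step~4. By Step~2, its head contains no column marker, so $k_j\ge3$, and its tail contains no row marker, so $k_j\le3$. Thus $k_j=3$. We regard this gadget as the last one attached and choose $y\in I$. Then Lemma~\ref{lem:transfer}(b) gives a lock of $B$, which is the final contradiction.
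\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:lock} and~\ref{lem:correct}, it suffices to satisfy~\eqref{eq:param}. For $(r,n)=(25,90)$, take $p=5$ and $\varphi=1$. If $r\ge33$ and $n\ge r+57$, take $\varphi=5$, so that the last two conditions hold. The first condition becomes $18p\le n\le26p$. Since $18(p+2)\le26p$ for $p\ge5$, these ranges, taken over all odd $p\ge 5$, cover every $n\ge90$.
\end{proof}

\subsection*{Remarks.}

We record two consequences. The first restates the theorem in terms of arrangements and of the mutation graph.

\begin{corollary}\label{cor:cells}
Suppose that $(r,n)$ or $(n-r,n)$ satisfies the hypothesis of Theorem~\ref{thm:main}. Then the mutation graph for rank $r$ and $n$ elements has an isolated vertex, and there is a simple arrangement of $n$ pseudohyperplanes in $\mathbb{RP}^{r-1}$ without a simplicial cell.
\end{corollary}

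\begin{proof}
Negating a chirotope on one basis corresponds to negating its dual on the complementary basis. So the dual of an oriented matroid without mutations has no mutation either. The statement on arrangements follows from the topological representation theorem~\cite[Chapter~5]{OM} and the correspondence between mutations and simplicial cells~\cite{RS}.
\end{proof}

If we only want to disconnect the mutation graph, two gadgets suffice and the frame plays no role. This is the $2$-sum argument mentioned in the introduction.

\begin{corollary}[$\ast$]\label{cor:seven}
For all $r\ge7$ and $n\ge r+25$, the mutation graph has a connected component that contains no realizable oriented matroid. In particular, it is disconnected.
\end{corollary}

\section{Conclusion}

We showed that a uniform oriented matroid need not have a mutation, and that examples exist for all sufficiently large ranks and coranks. The construction uses Theorem~\ref{thm:R} as a black box, so a smaller example with a mutation-free element improves the constants.

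Our method needs more rank than a single gadget can absorb, and it does not settle the Mutation Problem in small rank. The most interesting remaining case is rank four. In view of~\cite{PMR}, one may also ask whether reachability in the mutation graph is PSPACE-complete for some fixed rank.

\begin{thebibliography}{99}

\bibitem{OM} A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, and G.~M. Ziegler. \emph{Oriented Matroids}. Second edition, Cambridge University Press, 1999.

\bibitem{BR} J.~Bokowski and H.~Rohlfs. On a mutation problem for oriented matroids. \emph{European J. Combin.} 22:617--626, 2001.

\bibitem{PMR} M.~Bonamy, N.~Bousquet, M.~Heinrich, T.~Ito, Y.~Kobayashi, A.~Mary, M.~M\"uhlenthaler, and K.~Wasa. The perfect matching reconfiguration problem. arXiv:1904.06184, 2019.

\bibitem{CLY} M.~Celaya, G.~Loho, and C.~H. Yuen. Oriented matroids from triangulations of products of simplices. Preprint, 2020.

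\bibitem{HD} R.~A. Hearn and E.~D. Demaine. PSPACE-completeness of sliding-block puzzles and other problems through the nondeterministic constraint logic model of computation. \emph{Theoret. Comput. Sci.} 343:72--96, 2005.

\bibitem{Heuvel} J.~van den Heuvel. The complexity of change. In \emph{Surveys in Combinatorics 2013}, pages 127--160. Cambridge University Press, 2013.

\bibitem{KM} K.~Knauer and T.~Marc. Corners and simpliciality in oriented matroids and partial cubes. \emph{European J. Combin.} 112:103714, 2023.

\bibitem{LV} M.~Las Vergnas. Convexity in oriented matroids. \emph{J. Combin. Theory Ser. B} 29:231--243, 1980.

\bibitem{LW} J.~Lawrence and L.~Weinberg. Unions of oriented matroids. \emph{Linear Algebra Appl.} 41:183--200, 1981.

\bibitem{Levi} F.~Levi. Die Teilung der projektiven Ebene durch Gerade oder Pseudogerade. \emph{Ber. Math.-Phys. Kl. S\"achs. Akad. Wiss.} 78:256--267, 1926.

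\bibitem{Liu} G.~Liu. A counterexample to the extension space conjecture for realizable oriented matroids. \emph{J. London Math. Soc.} 101:175--193, 2020.

\bibitem{Mandel} A.~Mandel. \emph{Topology of Oriented Matroids}. PhD thesis, University of Waterloo, 1982.

\bibitem{RG} J.~Richter-Gebert. Oriented matroids with few mutations. \emph{Discrete Comput. Geom.} 10:251--269, 1993.

\bibitem{Ringel} G.~Ringel. Teilungen der Ebene durch Geraden oder topologische Geraden. \emph{Math. Z.} 64:79--102, 1956.

\bibitem{RS} J.-P. Roudneff and B.~Sturmfels. Simplicial cells in arrangements and mutations of oriented matroids. \emph{Geom. Dedicata} 27:153--170, 1988.

\bibitem{Santos} F.~Santos. Geometric bistellar flips. The setting, the context and a construction. arXiv:math/0601746, 2006.

\bibitem{Shannon} R.~W. Shannon. Simplicial cells in arrangements of hyperplanes. \emph{Geom. Dedicata} 8:179--187, 1979.

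\end{thebibliography}

\appendix
\section{Proofs omitted from Section~\ref{sec:main}}

Permuting $a,b,c,d$ permutes the three signs in~\eqref{eq:gp} and possibly negates all of them. Reordering $A$, or moving the last two entries to other fixed positions, leaves the three signs unchanged. We use both facts freely.

\subsection{Proof of Lemma~\ref{lem:lock}}

Every instance of~\eqref{eq:gp} in which $B$ occurs can be written so that $B=(A,a,c)$. Let $t_1,t_2,t_3$ be its three signs. Negating $\chi$ on $B$ negates $t_2$ and keeps $t_1$ and $t_3$. If $t_1\ne t_3$, the condition holds both before and after this change. If $t_1=t_3$, then $t_2=-t_1$ before the change, and the condition fails afterwards. The product in~\eqref{eq:lock} is
\[
\chi(A,b,c)\,\chi(A,d,c)\,\chi(A,a,b)\,\chi(A,a,d)=-t_1t_3 .
\]
So $t_1=t_3$ exactly when the rows $a,c$ and the columns $b,d$ form a lock. \qed

\subsection{Proof of Lemma~\ref{lem:attach}}

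Exchanging two adjacent entries of $B$ that both lie in $E$ leaves $\bar B$ unchanged and negates the second factor in~\eqref{eq:attach}. Exchanging any other two adjacent entries leaves $X$ unchanged and negates the first factor. Hence $\chi$ is alternating.

To check~\eqref{eq:gp}, let $X$ and $Y$ list the elements of $A$ in $E$ and in $F$, respectively, and let $k$ be the length of $X$. Name the four remaining elements $a,b,c,d$ so that those in $E$ come first, and let $q$ be the number of them in $E$. Write $[uv]:=\chi(X,u,v,Y)$. We must show that $[ab][cd]$, $-[ac][bd]$ and $[ad][bc]$ are not all equal. By~\eqref{eq:attach},
\[
[uv]=\begin{cases}
\Sigma(z_1,\dots,z_k,u,v,Y)\cdot G(X,z_{k+1},\dots,z_{16}) & \text{if } u,v\in F,\\[2pt]
\Sigma(z_1,\dots,z_k,z_{k+1},v,Y)\cdot G(X,u,z_{k+2},\dots,z_{16}) & \text{if } u\in E,\ v\in F,\\[2pt]
\Sigma(z_1,\dots,z_{k+2},Y)\cdot G(X,u,v,z_{k+3},\dots,z_{16}) & \text{if } u,v\in E.
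\end{cases}
\]
\begin{description}
\item[Case 1: $q\le1$.] The factors $G$ contribute the same sign to all three terms. What remains is an instance of~\eqref{eq:gp} for $\Sigma$, on the tuple $(z_1,\dots,z_k,Y)$ and the elements $a,b,c,d$, where $a$ is replaced by $z_{k+1}$ if $q=1$.
\item[Case 2: $q\ge3$.] The factors $\Sigma$ contribute the same sign to all three terms. What remains is an instance of~\eqref{eq:gp} for $G$, on the tuple $(X,z_{k+3},\dots,z_{16})$ and the elements $a,b,c,d$, where $d$ is replaced by $z_{k+2}$ if $q=3$.
\item[Case 3: $q=2$.] For $u\in\{a,b\}$ and $v\in\{c,d\}$, the sign $[uv]$ is a function of $u$ times a function of $v$. Hence $[ac][bd]=[ad][bc]$, so the second and third terms are opposite. \qed
\end{description}

\subsection{Proof of Lemma~\ref{lem:transfer}}

Order the basis as $B=(X,Y)$, so that $\bar B=(z_1,\dots,z_k,Y)$.

(a) If $k\ge1$, write $X=(X',x)$. If $k\le15$, fix $e\in E\setminus X$. For $a\in Y$ and $b\in F\setminus Y$, equation~\eqref{eq:attach} gives
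\begin{align*}
\chi(B_{a\to b})&=\Sigma(\bar B_{a\to b})\cdot G(X,z_{k+1},\dots,z_{16}),\\
\chi(B_{x\to b})&=\Sigma(\bar B_{z_k\to b})\cdot G(X',z_k,\dots,z_{16}),\\
\chi(B_{a\to e})&=\Sigma(\bar B_{a\to z_{k+1}})\cdot G(X,e,z_{k+2},\dots,z_{16}).
\end{align*}
In the given lock, replace $z_k$ by $x$ or $z_{k+1}$ by $e$, if one of them occurs. If $z_{k+1}$ does not occur, only the first two lines are needed, and the factor $G$ depends only on the row. If $z_{k+1}$ occurs, then $z_k$ does not, only the first and third lines are needed, and the factor $G$ depends only on the column. In both cases, the product~\eqref{eq:lock} is the same for $\chi$ as for $\Sigma$.

(b) The basis $C:=(X,f)$ of $R$ contains $f$. By Theorem~\ref{thm:R} and Lemma~\ref{lem:lock}, it has a lock in $R$, with rows in $X\cup\{f\}$ and columns in $E\setminus X$. For $a\in X$ and $b\in E\setminus X$, equations~\eqref{eq:G} and~\eqref{eq:attach} give
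\begin{align*}
\chi(B_{a\to b})&=\Sigma(z_1,z_2,z_3,Y)\cdot R(C_{a\to b}),\\
\chi(B_{y\to b})&=\Sigma(z_1,z_2,z_3,Y_{y\to z_4})\cdot R(C_{f\to b}).
\end{align*}
The factor $\Sigma$ depends only on the row. Replacing $f$ by $y$, if it occurs, therefore turns the lock of $C$ into a lock of $B$. \qed

\subsection{Proof of Lemma~\ref{lem:frame}}

For $a\in B$ and $b\notin B$, we have
\[
\Sigma(B_{a\to b})=\Sigma(B)\prod_{x\in B\setminus\{a\}}\sgn(a-x)\sgn(b-x)=\alpha(a)\,\beta(b)\,\sgn(b-a),
\]
where $\alpha(a):=\Sigma(B)\prod_{x\in B\setminus\{a\}}\sgn(a-x)$ and $\beta(b):=\prod_{x\in B}\sgn(b-x)$. Hence the product in~\eqref{eq:lock} is the sign of $(b-a)(b-c)(d-a)(d-c)$. It is negative if and only if exactly one of $b,d$ lies between $a$ and $c$. \qed

\subsection{Proof of Corollary~\ref{cor:seven}}

Take any uniform chirotope of rank $r$ on $n$ elements, choose two disjoint sequences of $16$ connectors, and attach two gadgets. Call the result $\chi$. Since $n-32\ge r-7$, we can fix a set $Y_0$ of $r-7$ elements outside $E^1\cup E^2$. Let $\mathcal C$ be the set of all bases $Y_0\cup X^1\cup X^2$ with $X^j\subseteq E^j$ and $\{|X^1|,|X^2|\}=\{3,4\}$.

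Consider a basis in $\mathcal C$, say with $|X^1|=3$. Regard the first gadget as the last one attached, and apply Lemma~\ref{lem:transfer}(b) with $y\in X^2$. We obtain a lock with rows in $X^1\cup\{y\}$ and columns in $E^1$, so all four witnesses belong to $\mathcal C$. The case $|X^2|=3$ is symmetric. By Lemma~\ref{lem:lock}, no basis in $\mathcal C$ is a mutation of a chirotope that agrees with $\chi$ on $\mathcal C$. By induction, every chirotope reachable from $\chi$ by mutations agrees with $\chi$ on $\mathcal C$.

Now fix a set $Y'\subseteq E^2$ of three elements and an element $y\in E^2\setminus Y'$. Contract $Y_0\cup Y'$ and restrict to $E^1\cup\{y\}$. This minor has rank four and is determined by the signs on $\mathcal C$. By~\eqref{eq:G} and~\eqref{eq:attach}, it equals $R$, with $y$ in the role of $f$, up to a global sign and a reorientation of $f$. Shannon's theorem~\cite{Shannon} says that every element of a realizable uniform oriented matroid lies in a mutation, so $R$ is not realizable. Realizability is preserved by minors and reorientations. Hence no oriented matroid in the component of $\chi$ is realizable. In particular, this component does not contain the alternating oriented matroid. \qed

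\end{document}
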